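\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathcal E}
\def\C{\mathcal C}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\cO{\mathcal O}
\def\ds{\partial_s}
\def\Ext{\operatorname{Ext}}

\begin{document}

\title{Stability of the geodesic X-ray transform and local lens rigidity for arbitrary caustics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a surface, conjugate points let singularities cancel in the geodesic X-ray transform, and no Sobolev stability estimate holds. We show that in dimension at least three such cancellation never occurs for a real-analytic non-trapping metric with strictly convex boundary, whatever its caustics. The transform on tensors of any order is stable with a finite loss of derivatives, and every such metric is locally lens rigid among smooth metrics.
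\end{abstract}

\section{Introduction}

A standard way to invert a Fourier integral operator is to compose it with its adjoint and treat the result as a pseudodifferential operator. Caustics spoil this. The composition acquires a second part, the artifact, and one must decide whether the artifact can hide a singularity of the unknown. For the geodesic X-ray transform $I$, the caustics come from conjugate points. On surfaces they do hide singularities, and they rule out all Sobolev stability estimates \cite{SU3,MSU}.

In dimension $n\ge3$ the question has been answered only under extra hypotheses; see \cite[Sec.~1.2]{IM}. Singularities can be recovered stably if every covector is conormal to a geodesic without conjugate points \cite{SU1}, or if there is a strictly convex foliation \cite{UV,SUV1}. They can also be recovered for certain regular conjugate loci whose artifact is associated with a canonical graph and has lower order \cite{SU3,BZ,HU}; see \cite{HK} for tensors. The graph condition can fail \cite{SU3}, and even a simple manifold need not have a convex foliation \cite{Am,La}. What else can happen is shown by the work of Felea and Greenleaf \cite{FG} on single source seismic data. There a cusp caustic produces an artifact that lies on a singular Lagrangian, an open umbrella, and is as strong as the pseudodifferential part.

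Here we settle the question for analytic metrics, with no condition on the conjugate points. Throughout, $M$ is a compact connected domain with smooth boundary in a real-analytic Riemannian manifold of dimension $n\ge3$. We assume that $\partial M$ is strictly convex and that $M$ is non-trapping. Let $M^\circ$ be the interior and $\Gamma$ the manifold of oriented maximal geodesics of $M^\circ$. For a symmetric $m$-tensor $f$, set
\[
If(\gamma)=\int f_{\gamma(t)}(\dot\gamma(t),\dots,\dot\gamma(t))\,dt .
\]
Let $d$ be the symmetrized covariant derivative and $\delta$ the divergence. As in \cite{Sh}, write $f=f^s+dp$ with $\delta f^s=0$ and $p|_{\partial M}=0$. Then $If$ depends only on $f^s$. For $m=0$ we put $f^s=f$.

\begin{theorem}\label{sing}
Let $f$ be a distributional symmetric $m$-tensor with compact support in $M^\circ$. If $If$ is smooth, then $f^s$ is smooth in $M^\circ$. If $If$ is analytic, then $f^s$ is analytic in $M^\circ$.
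\end{theorem}

\begin{theorem}\label{stab}
Let $K\subset M^\circ$ be compact and $m,j\ge0$. There are $N$ and $C$ such that every smooth symmetric $m$-tensor $f$ supported in $K$ satisfies
\begin{equation}\label{est}
\|f^s\|_{H^j(M)}\le C\|If\|_{H^N(\Gamma)}.
\end{equation}
Consequently, for every $k>N$,
\begin{equation}\label{holder}
\|f^s\|_{H^j(M)}\le C_k\|If\|_{L^2(\Gamma)}^{1-N/k}\,\|f\|_{H^k}^{N/k}.
\end{equation}
\end{theorem}

The supports of these functions $If$ lie in a fixed compact subset of $\Gamma$, so the norms are unambiguous. Estimate (\ref{est}) contains a uniqueness statement, but it is much stronger than one. On an analytic non-trapping surface with strictly convex boundary, $I$ is injective on functions \cite{MST}, while (\ref{est}) fails as soon as the interior of $K$ contains a pair of conjugate points \cite{MSU}.

The exponent in (\ref{holder}) can be taken close to $1$, which gives access to the nonlinear problem. The \emph{lens data} of a metric assign to the point and tangential direction at which a geodesic enters $M$ its length and the point and tangential direction at which it leaves.

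\begin{theorem}\label{lens}
Denote the analytic metric of $M$ by $g_0$. There are $k$ and $\epsilon>0$ with the following property. Let $g$ be a smooth metric on $M$ with $\|g-g_0\|_{C^k}<\epsilon$, inducing the same metric on $\partial M$ as $g_0$ and having the same lens data. Then $\psi^*g=g_0$ for a diffeomorphism $\psi$ of $M$ fixing $\partial M$ pointwise.
\end{theorem}

For $n\ge3$, lens rigidity is known when both metrics are analytic \cite{V}, under a convex foliation condition \cite{SUV2}, and locally near generic metrics having enough geodesics without conjugate points \cite{SU2}. The case of surfaces was recently settled by Stefanov \cite{St}. In Theorem~\ref{lens} the metric $g$ need not be analytic, and neither geometric condition is imposed. Our proof gives no value for $N$. In particular, we do not prove the sharp estimate with a loss of half a derivative, and Theorem~\ref{lens} is only local.

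Two of our ideas have parallels in \cite{FG}. One is to conjugate the operator to a normal form and separate the diagonal part from the artifact. The other is to treat the singular variety formed by the two as a single object, with attention to how its components are joined. In \cite{FG} this is done with one degenerate phase function. For arbitrary caustics no such formula is available, and we use modules over microdifferential operators \cite{SKK} instead. We attach to such a module a \emph{complexity}, which records how its constituents are joined, and study the most complex singularity of $f$. It must be cancelled along each geodesic conormal to it. We show that, as the geodesic turns, this cancellation cannot pass from the conjugate points ahead to those behind. For $n\ge3$ the geodesic can be turned until it is reversed, and this leads to a contradiction.

Sec.~\ref{sec model} starts from a model example, defines the complexity and proves the propagation theorem for it. Sec.~\ref{sec caustics} splits $If$ into contributions of conjugate points, and Sec.~\ref{sec normal} puts the diagonal contribution in normal form. The three theorems are proved in Sec.~\ref{sec removal}. The last steps, from regularity to uniqueness and from stability to rigidity, follow the scheme of Stefanov and Uhlmann \cite{SU1,SU2}.

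\section{A model cancellation and its complexity}\label{sec model}

\subsection{A singularity that changes hands}

The following example is only for orientation. On $\R^2_{s,y}$, with $H$ the Heaviside function, let
\[
w^+=H(s-1)\delta(y),\qquad w^-=H(1-s)\delta(y).
\]
Along the line of covectors $(s,0;0,dy)$ the sum $w^++w^-=\delta(y)$ is singular everywhere. Yet $w^+$ vanishes near $s=0$ and $w^-$ vanishes near $s=2$. So a singularity can be handed from one term to another, and an argument with wave front sets alone will not exclude this.

The exchange leaves a trace at $s=1$. There $w^+$ generates a module with two constituents, corresponding to $\delta(y)$ and $\delta(s-1)\delta(y)$, and the extension between them does not split. Thus $w^+$ is more complicated than the singularity that it takes over. The characteristic variety and its multiplicities do not fully express this: they are the same for $\delta(y)+\delta(s-1)\delta(y)$, which is a sum of two simple singularities. We need an invariant that sees the extension and does not increase under sums.

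\subsection{Microdifferential modules}

Let $Y$ be a real-analytic manifold and $\rho\in T^*Y\setminus0$. We write $\C$ for either of two sheaves. The first is Sato's sheaf of microfunctions. The second is its smooth analogue, whose stalk at $\rho$ consists of the distributions modulo those with $\rho$ outside their wave front set. A distribution vanishes in $\C_\rho$ exactly when $\rho$ is outside its analytic, respectively smooth, wave front set.

Both sheaves are modules over the sheaf $\E=\bigcup\E(k)$ of analytic microdifferential operators of finite order. In the smooth case an analytic symbol acts as a classical pseudodifferential symbol. All arguments through the proof of Theorem~\ref{sing} apply to both sheaves. We use the following standard facts; see \cite{SKK,KKK,Sch,Bj}, and \cite{H} for the smooth case. A \emph{module} is a finitely generated left $\E_\rho$-module, except when we speak of injective modules.

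\medskip\noindent{\bf (M1)} The sheaf $\E$ is coherent, and $\E_\rho$ and $\E(0)_\rho$ are Noetherian. The quotient $\cO=\E(0)/\E(-1)$ is the sheaf of holomorphic functions on the complexified projective cotangent bundle. A matrix over $\E(0)_\rho$ whose principal symbol is injective at $\rho$ has a left inverse.

A \emph{lattice} in a module $F$ is a finitely generated $\E(0)_\rho$-submodule $\Lambda$ that generates $F$. Put $\Lambda(k)=\E(k)\Lambda$. For $F\ne0$, the dimension $d(F)$ and multiplicity $\mu(F)$ of the $\cO_\rho$-module $\Lambda/\Lambda(-1)$ do not depend on $\Lambda$. We set $d(0)=-\infty$. In a short exact sequence the dimension of the middle term is the larger of the other two, and the multiplicities in that dimension add.

Each $F$ is the stalk of a coherent sheaf near $\rho$, denoted by the corresponding script letter $\cF$. Inclusions of modules, and homomorphisms into $\C_\rho$, extend to a neighborhood of $\rho$.

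\medskip
Order the polynomials in $\tau$ with nonnegative integer coefficients by their values at large $\tau$. This is a well-ordering. Put
\[
e(F)=\mu(F)\,\tau^{d(F)},\qquad e(0)=0 .
\]
Multiplicities of analytic sets are upper semicontinuous. Hence $e(\cF_{\rho'})\le e(F)$ for $\rho'$ near $\rho$, and equality forces every component of top dimension of the support at $\rho$ to pass through $\rho'$. A nonzero module is \emph{pure} if all its nonzero submodules have the same dimension.

\medskip\noindent{\bf (M2)} (Gabber--Kashiwara; see \cite[App.~IV, Thm.~4.11]{Bj}.) A pure module $S$ has a lattice $\Lambda$ such that all associated primes of $\Lambda/\Lambda(-1)$ have dimension $d(S)$.

\smallskip
We recall the construction. If $j$ is the codimension, then $S$ embeds in $\Ext^j(S',\E)$, where $S'=\Ext^j(S,\E)$. For a lattice $\Lambda'$ of $S'$, the lattice $\Ext^j_{\E(0)}(\Lambda',\E(0))$ has graded module contained in $\Ext^j_\cO(\Lambda'/\Lambda'(-1),\cO)$, whose associated primes all have height $j$. Intersect this lattice with $S$.

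The property in (M2) persists near $\rho$. In particular, $\cS_{\rho'}$ is zero or pure of dimension $d(S)$ for $\rho'$ near $\rho$.

\medskip\noindent{\bf (M3)} Let $(s,y)$ be coordinates, $\rho=(s_0,y_0;0,\eta_0)$, and let $L$ be the line $\{(s,y_0;0,\eta_0)\}$. If a column $h$ of elements of a module satisfies $\ds h=Bh$ with $B$ a matrix over $\E(0)_\rho$, then $\ds(Uh)=0$ for some invertible matrix $U$ over $\E(0)_\rho$. A section of $\C$ killed by $\ds$ along an interval of $L$ vanishes either everywhere or nowhere on that interval.

\medskip\noindent{\bf (M4)} Let $V$ be a section of $\C$ on $Y\times\R_t$ near the segment $\{(y,t;\eta,0):a\le t\le b\}$, vanishing at its endpoints. Then $\int_a^bV\,dt$ is a well-defined section of $\C$ near $(y,\eta)$. It is additive in the interval. It is zero if $V$ vanishes on the segment, or if $V=\partial_tV'$ with $V'$ of the same kind. For distributions supported in $a<t<b$ it is the usual integral. (In the smooth case, insert a cutoff in $t$.)

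\medskip\noindent{\bf (M5)} Let $Z\subset Y'\times Y$ be an analytic submanifold whose twisted conormal bundle is, near a given point, the graph of a canonical transformation. Let $T$ have as kernel a nonvanishing analytic density on $Z$. Near that point $T$ is an isomorphism of the sheaves $\C$, and conjugation by $T$ is an order-preserving isomorphism of the sheaves $\E$. Multiplying the density by an analytic function $b$ replaces $T$ by $TA$, where $A\in\E(0)$ has principal symbol $b$, transported to $T^*Y$. These are identities between full symbols, so they hold for both choices of $\C$.

\subsection{Chains}

We borrow some notions from Noetherian ring theory \cite{GW}. A nonzero module $S$ is \emph{critical} if all its proper quotients have smaller dimension. Equivalently, all its nonzero submodules have the same value of $e$. Such a module is pure, and any two of its nonzero submodules meet nontrivially. So its injective hull $J(S)$ is indecomposable.

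Every $F\ne0$ has a critical submodule: minimize $e$. It also has a critical quotient of dimension $d(F)$: take a maximal submodule among those with quotient of that dimension. Repeating the second construction, we can filter a pure module $F$ with critical quotients $S_i$ such that $\sum e(S_i)=e(F)$.

In an indecomposable injective module $J$, any two nonzero submodules meet nontrivially. Hence all its critical submodules have the same $e$ and $d$, which we denote by $e(J)$ and $d(J)$. Every nonzero finitely generated submodule of $J$ has dimension at least $d(J)$.

\begin{definition}
A \emph{chain} is a sequence $J_0\to J_1\to\dots\to J_\ell$ of homomorphisms between indecomposable injective $\E_\rho$-modules, none of them one-to-one, with $d(J_0)\le\dots\le d(J_\ell)$. Its \emph{weight} is $\sum e(J_i)$. An \emph{end map} on $F$ is the composite $F\to J_\ell$ of the chain with a homomorphism $F\to J_0$. The chain \emph{occurs} in $F$ if it has a nonzero end map on $F$. The empty chain has weight $0$ and occurs in every module.
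\end{definition}

The weight of a nonempty chain has degree $d(J_\ell)$.

\begin{lemma}\label{formal}
\begin{enumerate}
\item[(a)] A chain occurring in a submodule or quotient of $F$ occurs in $F$. A chain occurring in $F_1+F_2$ occurs in $F_1$ or in $F_2$.
\item[(b)] If $R\subset F$, a chain occurring in $F$ splits into an initial segment occurring in $R$ and a final segment occurring in $F/R$.
\item[(c)] If a nonempty chain occurs in $F$, each $J_i$ contains a nonzero quotient of $F$, so $d(J_\ell)\le d(F)$. If also $d(F/F')<d(J_\ell)$, the chain occurs in $F'$.
\item[(d)] A chain occurring in a pure module $F$ has weight at most $e(F)$. If $F$ is critical, equality holds only for the one-term chain $J(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because maps into $J_0$ extend from submodules. For (b), split before the first $i$ for which $F\to J_i$ vanishes on $R$, if there is one. The first claim of (c) is clear. For the second, a nonzero end map has image of dimension at least $d(J_\ell)$, so it cannot factor through $F/F'$.

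For (d), let $F$ be critical. If $d(J_\ell)<d(F)$, the weight is less than $e(F)$. Otherwise a nonzero end map has image of dimension $d(F)$ and is therefore one-to-one. Then $J_0=J(F)$. Also $\ell=0$, since for $\ell>0$ the kernel of $J_0\to J_\ell$ would meet $F$. The pure case follows from (b) and a filtration with critical quotients.
\end{proof}

Call a pair $R\subset G$ \emph{tight} if $S=G/R$ is critical of dimension $d(G)$, and
\[
e(G'\cap R)=e(R)\quad\text{for every submodule $G'\subset G$ not contained in $R$.}
\]

\begin{lemma}\label{extend}
Let $R\subset G$ be tight. Let $\varphi:G\to J$ be a map to an indecomposable injective module, with $\varphi(R)\neq0$ and $d(J)=d(R)$. Then there is $\beta:J\to J(S)$, not one-to-one, with $\beta\varphi\ne0$.
\end{lemma}

\begin{proof}
Since $\varphi(R)$ has dimension $d(R)$, we have $e(R\cap\ker\varphi)<e(R)$. Tightness gives $\ker\varphi\subset R$, so $\varphi(G)/\varphi(R)\simeq S$. Extend $\varphi(G)\to S\subset J(S)$ to $J$. The extension kills $\varphi(R)$.
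\end{proof}

Every $F\neq0$ contains finitely many tight pairs $R_i\subset G_i$ such that
\begin{equation}\label{cover}
d(G_i)=d(F),\qquad d\Big(F\Big/\sum G_i\Big)<d(F).
\end{equation}
Indeed, let $F'$ be the sum of those already chosen, and suppose $d(F/F')=d(F)$. Take $F''\supset F'$ with $F/F''$ critical of dimension $d(F)$. Among the submodules $G\not\subset F''$, choose one that minimizes $e(G\cap F'')$. Then $G\cap F''\subset G$ is tight and $G\not\subset F'$. The process stops because $F$ is Noetherian. Write $S_i=G_i/R_i$, and note that $e(R_i)<e(F)$.

\begin{proposition}\label{complexity}
Among the chains occurring in $F$ there is one of largest weight. Call this weight the \emph{complexity} $c(F)$. If $F\ne0$, it has degree $d(F)$, and
\begin{equation}\label{rec}
c(F)=\max_i\big(c(R_i)+e(S_i)\big).
\end{equation}
Moreover $c(\cF_{\rho'})\le c(F)$ for all $\rho'$ near $\rho$.
\end{proposition}

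\begin{proof}
We use induction on $e(F)$; the case $F=0$ is trivial. If $R_i\neq0$, a chain of weight $c(R_i)$ in $R_i$ ends in dimension $d(R_i)$. Extend its map $R_i\to J_0$ to $G_i$. By Lemma~\ref{extend} we can append $J(S_i)$ and obtain a chain occurring in $G_i$. If $R_i=0$, use the chain $J(S_i)$ alone. So the right side of (\ref{rec}) is attained.

Now consider a chain occurring in $\cF_{\rho'}$, with $\rho'$ near or equal to $\rho$. If its weight has degree less than $d(F)$, it is less than the right side of (\ref{rec}). Otherwise, by (\ref{cover}) and Lemma~\ref{formal}(a),(c), it occurs in some $(\cG_i)_{\rho'}$. It splits into segments occurring in $(\cR_i)_{\rho'}$ and $(\cS_i)_{\rho'}$, whose weights $\kappa_1,\kappa_2$ satisfy
\begin{equation}\label{split}
\kappa_1\le c(R_i),\qquad \kappa_2\le e\big((\cS_i)_{\rho'}\big)\le e(S_i).
\end{equation}
The first bound is the induction hypothesis. The second follows from (M2) and Lemma~\ref{formal}(d).
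\end{proof}

For $u\in\C_\rho$ put $c(u)=c(\E_\rho u)$. This is zero only if $u=0$. By Lemma~\ref{formal}(a),
\begin{equation}\label{max}
c(u_1+u_2)\le\max\big(c(u_1),c(u_2)\big).
\end{equation}
The complexity of the germs of a section of $\C$ is upper semicontinuous, because the module generated at $\rho'$ is a quotient of the stalk of the coherent extension from $\rho$. Complexity is invariant under analytic changes of variables and under the operators in (M5). In the model example $c(\delta(y))=\tau$, while $c(w^\pm)=2\tau$ at $s=1$.

\subsection{Propagation of flat chains}

Fix coordinates $(s,y)$ and a line $L$ as in (M3). Call an element of a module \emph{horizontal} if $\ds$ kills it. Call a module \emph{flat} if it is generated by horizontal elements. This use of the word is unrelated to homological flatness.

\begin{lemma}\label{serre}
A module is flat if and only if $\sum_k\E(0)\ds^kh$ is finitely generated over $\E(0)$ for each of its elements $h$. It suffices to check this on generators. Submodules, quotients and extensions of flat modules are flat.
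\end{lemma}

\begin{proof}
If horizontal elements $h_i$ generate the module, it is the union of the sets $\sum_i\E(k)h_i$. These are stable under $\ds$ and Noetherian over $\E(0)$, so the condition holds.

The condition on $h$ is equivalent to an equation $\ds^rh=\sum_{k<r}B_k\ds^kh$ with $B_k\in\E(0)$. Given such an equation, (M3) applied to the column $(\ds^kh)_{k<r}$ gives horizontal generators of $\E h$. The condition clearly passes to submodules and quotients. It passes to extensions because a product of two such monic operators is again one.
\end{proof}

\begin{lemma}\label{translate}
Let $P\subset Q$ be flat modules at $\rho\in L$. For $\rho'\in L$ near $\rho$, translation in $s$ identifies the pair $P\subset Q$ with $\mathcal P_{\rho'}\subset\mathcal Q_{\rho'}$. If $Q\subset\C_\rho$, then $\mathcal Q_{\rho'}\to\C_{\rho'}$ is one-to-one.
\end{lemma}

\begin{proof}
Horizontal generators $h_1,\dots,h_r$ give a surjection $(\E/\E\ds)^r\to Q$. Its kernel and the preimage of $P$ are flat by Lemma~\ref{serre}. An element of $\E/\E\ds$ has a unique representative $A(s,y,D_y)$, and it is horizontal exactly when $A$ is independent of $s$. So both submodules have generators independent of $s$. This proves the first claim.

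Likewise, the kernel of $(\E/\E\ds)^r\to\C$ at $\rho'$ is generated by vectors $(A_i)$ independent of $s$. These are defined along all of $L$. The section $\sum A_ih_i$ is horizontal on the interval from $\rho$ to $\rho'$ and vanishes at $\rho'$. By (M3) it vanishes at $\rho$. Thus $(A_i)$ is a relation of $Q$, and by translation it is a relation of $\mathcal Q_{\rho'}$.
\end{proof}

The next lemma is a variant of the principle that regularity of a pure system can be tested generically; compare \cite{KK,vdE}.

\begin{lemma}\label{generic}
Let $S$ be pure at $\rho$, and let $\rho'$ be near or equal to $\rho$. Suppose that $e(\cS_{\rho'})=e(S)$, and that $\cS_{\rho'}$ has a flat submodule with quotient of smaller dimension. Then $S$ is flat.
\end{lemma}

\begin{proof}
Extend the lattice $\Lambda$ of (M2), and a set of its generators, to a small complex neighborhood $W$ of $\rho$. Choose $W$ so that the irreducible components $Z_1,\dots,Z_r$ of the support in $W$ represent those at $\rho$, and so that $\Lambda/\Lambda(-1)$ has no other associated components. The support of any section of $\Lambda(k)/\Lambda(k-1)$ over $W$ is then a union of some of the $Z_i$.

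The equality of multiplicities implies $\rho'\in Z_i$ for all $i$. So there are points $z_i\in Z_i$ near $\rho'$ at which $\cS$ is generated by horizontal sections. Let $h$ be one of the generators of $\Lambda$. As in Lemma~\ref{serre}, there is $k_0$ such that $\ds^kh\in\Lambda(k_0)$ at every $z_i$, for every $k$.

Suppose $\ds^kh\in\Lambda(k_1)$ on $W$ with $k_1>k_0$. Its class modulo $\Lambda(k_1-1)$ vanishes near each $z_i$, and hence on $W$. Descending from $k_1=k$, we get $\ds^kh\in\Lambda(k_0)$ on $W$ for all $k$. Since $\Lambda(k_0)$ is Noetherian at $\rho$, Lemma~\ref{serre} applies.
\end{proof}

Call an indecomposable injective module \emph{flat} if it has a nonzero flat submodule. By Lemma~\ref{generic} with $\rho'=\rho$, all its critical submodules are then flat. A chain is \emph{flat} if all its terms are. By Lemma~\ref{formal}(c), every chain occurring in a flat module is flat.

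\begin{definition}
A module is \emph{$\kappa$-active} if a flat chain of weight $\kappa$ occurs in it. A germ $u\in\C_\rho$ is $\kappa$-active if $\E_\rho u$ is.
\end{definition}

\begin{proposition}\label{key}
Let $F$ be a module at $\rho\in L$ with $c(F)\le\kappa$. For all $\rho'\in L$ near $\rho$:
\begin{enumerate}
\item[(i)] if $\cF_{\rho'}$ is $\kappa$-active, so is $F$;
\item[(ii)] if $F\subset\C_\rho$ is $\kappa$-active, so is the image of $\cF_{\rho'}$ in $\C_{\rho'}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{complexity} we may assume $\kappa=c(F)>0$. We use induction on $e(F)$ and the tight pairs in (\ref{cover}).

(i) A flat chain of weight $\kappa$ in $\cF_{\rho'}$ occurs in $\cG_{\rho'}$ for one of these pairs $R\subset G$, and it splits as in (\ref{split}). Since $c(R)+e(S)\le\kappa$, all the inequalities in (\ref{split}) are equalities. By induction $R$ is $c(R)$-active.

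Filter the pure module $\cS_{\rho'}$ with critical quotients, and split the final segment accordingly. By Lemma~\ref{formal}(d) the pieces are the injective hulls of these quotients. So the quotients are flat, and hence so is $\cS_{\rho'}$. Lemma~\ref{generic} shows that $S$ is flat. Appending $J(S)$ to a flat chain of weight $c(R)$ in $R$, as in the proof of Proposition~\ref{complexity}, shows that $F$ is $\kappa$-active.

(ii) The same splitting at $\rho$ gives a tight pair $R\subset G\subset F$ such that $S$ is flat, $R$ is $\kappa'$-active for $\kappa'=c(R)$, and $\kappa=\kappa'+e(S)$. If $R=0$, Lemma~\ref{translate} embeds a translate of $S$ in the image of $\cF_{\rho'}$, and we are done. So let $R\ne0$.

Let $R_0$ be the intersection of the kernels of all end maps $\varphi:R\to J_\ell$ of flat chains of weight $\kappa'$. Then $R_0$ is not $\kappa'$-active, because end maps on $R_0$ extend to $R$. We claim that $P=R/R_0$ is flat of dimension $d(R)$.

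A nonzero image $\varphi(R)$ has dimension $d(J_\ell)=d(R)$. It is critical. Otherwise it would have a proper critical quotient $S'$ of the same dimension. Extending $\varphi(R)\to J(S')$ to $J_\ell$ would then lengthen the chain, contrary to $c(R)=\kappa'$. Being critical and contained in the flat module $J_\ell$, the image $\varphi(R)$ is flat.

It follows that the quotient of $R$ by finitely many of these proper kernels is flat and pure of dimension $d(R)$. Its multiplicity is at most $\mu(R)$ and increases whenever the intersection decreases. So $R_0$ is a finite intersection, and the claim follows.

By Lemma~\ref{serre}, $Q=G/R_0$ is flat. The pair $P\subset Q$ is tight. Indeed, if $R_0\subset G'\subset G$ and $G'\not\subset R$, then $R/(G'\cap R)$ has dimension less than $d(R)=d(P)$. By Lemma~\ref{translate}, the pair $\mathcal P_{\rho'}\subset\mathcal Q_{\rho'}$ is also tight. Its quotient $\cS_{\rho'}$ is flat, with $e(\cS_{\rho'})=e(S)$.

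Let $R_0'\subset R'\subset G'$ now denote the images in $\C_{\rho'}$ of the extensions of $R_0\subset R\subset G$. By induction $R'$ is $\kappa'$-active, and by (i) $R_0'$ is not. Take a flat chain of weight $\kappa'$ with a nonzero end map on $R'$, and extend this to an end map $\varphi:G'\to J_\ell$. It must vanish on $R_0'$. So it induces a map $\mathcal Q_{\rho'}\to J_\ell$ that is nonzero on $\mathcal P_{\rho'}$, and $d(J_\ell)=d(\mathcal P_{\rho'})$. Lemma~\ref{extend} gives $\beta:J_\ell\to J(\cS_{\rho'})$, not one-to-one, with $\beta\varphi\ne0$. The lengthened chain is flat, has weight $\kappa$, and occurs in $G'$.
\end{proof}

We can now show that the price paid in the model example is always due.

\begin{theorem}\label{exchange}
Let $w^+,w^-$ be sections of $\C$ along the part $0\le s\le\pi$ of $L$, with $c(w^\pm)\le\kappa$ at every point. Suppose that $c(w^+)<\kappa$ at $s=0$ and $c(w^-)<\kappa$ at $s=\pi$. If $w^++w^-$ generates a flat module at $s=0$, then $c(w^++w^-)<\kappa$ there.
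\end{theorem}

\begin{proof}
By Proposition~\ref{key}, the set where $w^-$ is $\kappa$-active is open and closed in $[0,\pi]$. It omits $\pi$, so it is empty. Thus neither $w^+$ nor $w^-$ is $\kappa$-active at $s=0$. By Lemma~\ref{formal}(a), their sum is not $\kappa$-active there. Every chain occurring in the module generated by the sum is flat, so none has weight $\kappa$. Now use (\ref{max}).
\end{proof}

\section{The geodesic transform with arbitrary caustics}\label{sec caustics}

Let $X$ be the geodesic vector field on $SM^\circ$. The space $\Gamma$ of its orbits is an analytic manifold of dimension $2n-2$, and the quotient map $q:SM^\circ\to\Gamma$ is an analytic submersion. The transform $If$ is the integral of $\hat f(x,v)=f_x(v,\dots,v)$ over the fibers of $q$. Its canonical relation is parametrized by
\[
C=\{\lambda=(x,v,\xi):\ (x,v)\in SM^\circ,\ \xi\in T^*_xM\setminus0,\ \xi(v)=0\}.
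\]
For $\lambda\in C$, the pullback of $\xi$ to $SM^\circ$ at $(x,v)$ annihilates $X$. It therefore equals $q^*\zeta$ for a unique covector $\zeta$ at $z=q(x,v)$. The left projection is $\pi_L(\lambda)=(z,\zeta)$.

The fiber of $\pi_L$ over $(z,\zeta)$ corresponds to the times along the geodesic $z$ at which $q^*\zeta$ annihilates all vertical vectors. Its points lie over mutually conjugate points \cite{MSU}. We order them by time. They are isolated, for the following reason. At $\lambda=(x,v,\xi)$, choose a vertical vector field $\Theta$ that moves $v$ in the direction of $\xi$. Then $[\Theta,X]$ projects to a nonzero multiple of the vector dual to $\xi$. Since $q^*\zeta$ is invariant under the flow,
\begin{equation}\label{simple}
X\big(q^*\zeta(\Theta)\big)=q^*\zeta([X,\Theta])\ne0 .
\end{equation}
Hence there is $\epsilon>0$ such that no $\lambda'$ near $\lambda$ has another point of its fiber within time $2\epsilon$.

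The microsupport of $\hat f$ consists of pullbacks of covectors on $M^\circ$. So we can use (M4) to define the \emph{local contribution}
\[
u_\lambda=\int_{-\epsilon}^{\epsilon}\hat f\,dt\ \in\ \C_{\pi_L(\lambda)},
\]
where time is measured from an analytic transversal through $(x,v)$. This makes sense for every distributional tensor on $M^\circ$. If $f=dp$, then $\hat f=X\hat p$, and so $u_\lambda=0$.

Now let $f$ have compact support, and suppose that $If$ is zero in $\C$ everywhere. Let $u_\lambda^+$ be the sum of the contributions of the later points in the fiber of $\lambda$, and $u_\lambda^-$ that of the earlier points. These sums are finite because $M$ is non-trapping. They form the artifact. By (M4),
\begin{equation}\label{three}
u_\lambda^-+u_\lambda+u_\lambda^+=0 .
\end{equation}

As $\lambda$ varies near a given point of $C$, each term in (\ref{three}) is the germ at $\pi_L(\lambda)$ of one fixed section of $\C$. These sections are the integrals of $\hat f$ over $[a,-\epsilon]$, $[-\epsilon,\epsilon]$ and $[\epsilon,b]$, where $a$ and $b$ lie beyond the support. This remains true when conjugate points enter or leave the fiber, so we need no information about the caustics.

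Put $c(\lambda)=c(u_\lambda)$. This function is upper semicontinuous, is invariant under positive scaling of $\xi$, and vanishes if $x\notin\operatorname{supp}f$. By compactness it attains a maximum $\kappa$. By (\ref{max}),
\begin{equation}\label{bound}
c(u_\lambda^\pm)\le\kappa\qquad\text{for all }\lambda\in C.
\end{equation}

Finally, the reversal $v\mapsto-v$ induces an analytic diffeomorphism of $\Gamma$ and multiplies $\hat f$ by $(-1)^m$. It maps fibers of $\pi_L$ to fibers and reverses their order. Thus
\begin{equation}\label{reverse}
c(x,-v,\xi)=c(x,v,\xi).
\end{equation}

\section{A normal form for the local contributions}\label{sec normal}

Fix $(x_0,\xi_0)\in T^*M^\circ\setminus0$. Choose an analytic orthonormal frame $e_1,\dots,e_n$ on a neighborhood $U$ of $x_0$, with $e_n(x_0)$ in the direction of $\xi_0$. Write unit vectors as
\[
v=\cos\theta\sum_{i<n}\omega_ie_i+\sin\theta\,e_n,\qquad\omega\in S^{n-2},\quad|\theta|<\pi/2 .
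\]
Let $Y=U\times S^{n-2}$ and $\Pi(x,v)=(x,\omega)$. Then $\dim Y=\dim\Gamma$. The directions at $x_0$ annihilated by $\xi_0$ are those with $\theta=0$. They give points
\[
\lambda(\omega)=(x_0,\omega,\xi_0)\in C,\qquad\rho(\omega)=(x_0,\omega;\xi_0,0)\in T^*Y .
\]
Let $T\phi$ be the integral of $\Pi^*\phi$ over short geodesic segments near $x_0$, as in (M4). Let $f_\alpha$ be the components of $f$ in the frame, so that $\hat f=\sum v^\alpha f_\alpha$. We also regard the $f_\alpha$ as distributions on $Y$ independent of $\omega$.

\begin{lemma}\label{normal}
The operator $T$ satisfies the hypothesis of (M5) near each $\rho(\omega)$, and takes $\C_{\rho(\omega)}$ to $\C_{\pi_L(\lambda(\omega))}$. Moreover
\begin{equation}\label{nf}
T^{-1}u_{\lambda(\omega)}=\sum_\alpha A_\alpha f_\alpha ,
\end{equation}
where the $A_\alpha\in\E(0)$ do not depend on $f$, and the principal symbol of $A_\alpha$ at $\rho(\omega)$ is the value of $v^\alpha$ at $\theta=0$.
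\end{lemma}

\begin{proof}
The fibers of $q$ and $\Pi$ are the orbits of the independent vector fields $X$ and $\Theta=\partial_\theta$. So $(q,\Pi)$ locally embeds $SM^\circ$ in $\Gamma\times Y$, and the kernel of $T$ is a nonvanishing analytic density on the image.

The twisted conormal bundle of the image is the set of covectors on $SM^\circ$ that annihilate both $X$ and $\Theta$. Its maps to $T^*\Gamma$ and $T^*Y$ are the symplectic reductions of the two hypersurfaces defined by these conditions. Both maps are local diffeomorphisms wherever the Poisson bracket of the two defining functions is nonzero. At the pullback of $\xi_0$ this bracket is $\pm\xi_0(e_n)\ne0$, as in (\ref{simple}).

The term $v^\alpha f_\alpha$ of $\hat f$ contributes the same operator with density multiplied by $v^\alpha$, applied to $f_\alpha$. Now apply (M5).
\end{proof}

Since $n\ge3$, any $\omega_0\in S^{n-2}$ is joined to $-\omega_0$ by half of a great circle. After a rotation, $\omega_0=(1,0,\dots,0)$, and near this circle we can write
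\[
\omega=\big(\sqrt{1-|\omega''|^2}\cos s,\ \sqrt{1-|\omega''|^2}\sin s,\ \omega''\big),\qquad\omega''\in\R^{n-3}.
\]
In the coordinates $(s,y)$, with $y=(x,\omega'')$, the points $\rho(\omega)$ over the half circle form the part $0\le s\le\pi$ of a line $L$ as in (M3). The $f_\alpha$ are horizontal. By (\ref{nf}) and Lemma~\ref{serre}, \emph{the germ $T^{-1}u_{\lambda(\omega)}$ generates a flat module at each of these points.}

\section{Removal of the artifact}\label{sec removal}

\begin{proof}[Proof of Theorem~\ref{sing}]
Take the smooth or the analytic sheaf $\C$, according to the hypothesis. We first show that the maximum $\kappa$ in Sec.~\ref{sec caustics} is zero.

Suppose $\kappa>0$. Choose a fiber of $\pi_L$ on which $\kappa$ is attained. Let $\lambda_0=(x_0,v_0,\xi_0)$ be the \emph{last} point of this fiber with $c(\lambda_0)=\kappa$. By (\ref{max}), $c(u^+_{\lambda_0})<\kappa$. The points preceding $\lambda_1=(x_0,-v_0,\xi_0)$ in its fiber are the reversals of those following $\lambda_0$. So (\ref{reverse}) and (\ref{max}) give $c(u^-_{\lambda_1})<\kappa$.

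Join $v_0$ to $-v_0$ by a half circle as in Sec.~\ref{sec normal}, and set $w^\pm=T^{-1}u^\pm_{\lambda(\omega)}$ along it. These are sections of $\C$ along $L$, by the remark following (\ref{three}). By (\ref{bound}) they have complexity at most $\kappa$ everywhere. We have just seen that $c(w^+)<\kappa$ at $s=0$ and $c(w^-)<\kappa$ at $s=\pi$. By (\ref{three}), their sum is $-T^{-1}u_{\lambda(\omega)}$, which generates a flat module. Theorem~\ref{exchange} gives $c(\lambda_0)<\kappa$, a contradiction.

Thus all local contributions of $f$ vanish. Those of $dp$ vanish too, and hence so do those of $h=f^s$. Fix $(x_0,\xi_0)$ and $\omega_0$. By (\ref{nf}), $\sum A_\alpha h_\alpha=0$ at $\rho(\omega_0)$. Differentiate this equation repeatedly in local coordinates on $S^{n-2}$. Since the $h_\alpha$ are independent of $\omega$, we obtain equations of order zero. Their principal symbols at $\rho(\omega_0)$ send a tensor $b$ to the derivatives at $\omega_0$ of the function $\omega\mapsto b(\omega,\dots,\omega)$.

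If all these derivatives vanish, then $b$ restricts to zero on $\ker\xi_0$. Finitely many of them suffice for this conclusion, since $b$ ranges over a finite-dimensional space. Add the equation $\delta h=0$, normalized to have order zero. Its symbol is a nonzero multiple of contraction with $\xi_0$. The combined system has injective symbol, so $h_\alpha=0$ at $\rho(\omega_0)$ by (M1). Therefore $(x_0,\xi_0)$ is not in the wave front set of $h$.
\end{proof}

\noindent{\bf Remark.} For $m=0$ one may insert any nonvanishing analytic weight on $SM^\circ$. Then (\ref{nf}) reads $T^{-1}u_\lambda=Af$ with $A$ invertible. So $c(\lambda(\omega))$ is the complexity of $f$ at $\rho(\omega)$, which is independent of $\omega$, and (\ref{reverse}) still holds. Theorems~\ref{sing} and \ref{stab} therefore apply to such weighted transforms, with the same proofs.

\subsection{Stability}

Let $r$ be the distance to $\partial M$. Choose $r_0>0$ so that the collar $\{r\le4r_0\}$ misses $K$ and is foliated by strictly convex level sets of $r$. A geodesic in this collar that points outward continues outward until it leaves $M$. Put $K'=\{r\ge r_0\}$.

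\begin{lemma}\label{unique}
If $f\in L^2$ is supported in $K'$ and $If=0$, then $f^s=0$.
\end{lemma}

\begin{proof}
By Theorem~\ref{sing}, $h=f^s$ is analytic in $M^\circ$. If $m=0$, it vanishes near $\partial M$, and we are done. Let $m\ge1$ and $f=h+dp$. In $\Omega=\{0<r<r_0\}$, the tensor $p$ solves the elliptic system $\delta dp=0$ and is analytic.

For $(x,v)\in SM^\circ$, follow the geodesic $\gamma$ with these initial data to a time $b\geq0$ at which it lies in $\Omega$ and points outward. Set
\[
w(x,v)=\int_0^b\hat h(\gamma,\dot\gamma)\,dt+\hat p(\gamma(b),\dot\gamma(b)).
\]
This does not depend on $b$, since $h+dp=0$ in $\Omega$. Hence $w$ is analytic on $SM^\circ$, and $Xw=-\hat h$.

For $x\in\Omega$, the difference $w-\hat p$ equals $\int_0^b\hat f\,dt$ almost everywhere. This integral is zero for outward $v$. For inward $v$ it equals $If(\gamma)$, which is also zero. So $w=\hat p$ over $\Omega$.

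Thus, over an open set, $w(x,\cdot)$ is the restriction to the sphere of a homogeneous polynomial of degree $m-1$. By analyticity this holds over all of $M^\circ$. Therefore $w=\hat p_1$ for a tensor $p_1$ with $dp_1=-h$, and $p_1=p$ in $\Omega$. Then $f=d(p-p_1)$ with $p-p_1$ compactly supported, so $f^s=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stab}]
We may assume $j\ge1$. Consider the tensors $f\in L^2$ supported in $K'$ for which $If$ is smooth. They form a Fr\'echet space with seminorms $\|f\|_{L^2}$ and $\|If\|_{H^N}$, $N\ge0$. For such $f$, the tensor $f^s$ is smooth in $M^\circ$ by Theorem~\ref{sing}. It is smooth up to $\partial M$ by elliptic boundary regularity for $p$. The map $f\mapsto f^s$ is continuous in $L^2$, so the closed graph theorem gives $N$ and $C$ with
\begin{equation}\label{cg}
\|f^s\|_{H^j(M)}\le C\big(\|If\|_{H^N}+\|f\|_{L^2}\big).
\end{equation}

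Now let $f$ be smooth and supported in $K$. In the collar $\{r<4r_0\}$ we have $dp=-f^s$, and $p=0$ on $\partial M$. Integrate $X\hat p=-\widehat{f^s}$ along outward geodesics. The Cauchy--Schwarz inequality and the invariance of Liouville measure give
\[
\|p\|_{L^2(\{r<4r_0\})}\le C\|f^s\|_{L^2}.
\]
Here we use that a tensor is controlled by its values on a hemisphere.

Choose $\chi$ smooth, equal to $1$ for $r\le r_0$ and to $0$ for $r\ge3r_0$. Put $f'=f^s+d(\chi p)$. It is supported in $K'$ and has the same transform and the same solenoidal part as $f$. Also $\|f'\|_{L^2}\le C\|f^s\|_{L^2}$. For $m=0$, simply take $f'=f$. Applying (\ref{cg}) to $f'$ gives
\begin{equation}\label{cg2}
\|f^s\|_{H^j(M)}\le C\big(\|If\|_{H^N}+\|f^s\|_{L^2}\big).
\end{equation}

If (\ref{est}) failed, there would be $f_i$ with $\|f_i^s\|_{L^2}=1$ and $If_i\to0$ in $H^N$. Pass to a subsequence along which $f_i'$ converges weakly in $L^2$ to some $f'$ supported in $K'$. By (\ref{cg2}) and Rellich's theorem, we may also assume $f_i^s\to(f')^s$ strongly in $L^2$. Then $If'=0$ and $\|(f')^s\|_{L^2}=1$, contrary to Lemma~\ref{unique}.

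Finally, (\ref{holder}) follows by interpolating $H^N$ between $L^2$ and $H^k$ and using $\|If\|_{H^k}\le C\|f\|_{H^k}$.
\end{proof}

By approximation, with $K$ slightly enlarged, (\ref{holder}) holds for all $f\in H^k$ supported in $K$.

\subsection{Lens rigidity}

\begin{proof}[Proof of Theorem~\ref{lens}]
Each change of variables below costs a fixed number of derivatives, which we allow for in the choice of $k$.

At a strictly convex boundary, the lens data and the boundary metric determine the full jet of the metric in boundary normal coordinates \cite{LSU,SU2}. After a diffeomorphism that fixes $\partial M$ and is close to the identity, we may thus assume that $g-g_0$ vanishes to infinite order on $\partial M$. Extend $g$ by $g_0$.

Let $M_1$ be a slightly larger parallel domain, such that $M_1\setminus M^\circ$ is foliated by strictly convex hypersurfaces. It is non-trapping, and the two metrics have the same lens data on it. From now on $d$, $\delta$, $I$ and $f^s$ refer to $(M_1,g_0)$.

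We first fix a gauge with compact support. By the slice theorem \cite[Thm.~2.1]{CDS}, there is a diffeomorphism $\psi_1$ of $M_1$, fixing $\partial M_1$, such that $f_1=\psi_1^*g-g_0$ satisfies $\delta f_1=0$. It tends to the identity, in as many derivatives as we need, as $g$ tends to $g_0$. Write $\psi_1(x)=\exp_xp(x)$, so that $p=0$ on $\partial M_1$.

Let $A$ be the outer half of the collar $M_1\setminus M$. Since $g=g_0$ on $\psi_1(A)$, we have
\[
f_1=2dp+O(|p|^2+|\nabla p|^2)\quad\text{on }A .
\]
Korn's inequality on $A$, for fields vanishing on $\partial M_1$, and the smallness of $\|p\|_{C^1}$ give $\|p\|_{H^1(A)}\le C\|f_1\|_{L^2}$.

Fix a cutoff $\chi$ equal to $1$ near the closure of $M_1\setminus A$ and to $0$ near $\partial M_1$. Put $\psi(x)=\exp_x(\chi p)$ and $f=\psi^*g-g_0$. Then $f$ is supported in a fixed compact subset of $M_1^\circ$, and
\[
f=f_1+2d\big((\chi-1)p\big)+\varrho,\qquad\|\varrho\|_{L^2}\le C\|p\|_{C^1}\|p\|_{H^1(A)}\le\tfrac12\|f_1\|_{L^2}.
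\]
Thus $\|f\|_{L^2}\le C\|f_1\|_{L^2}$ and $f^s=f_1+\varrho^s$. The solenoidal projection is orthogonal, so
\begin{equation}\label{gauge}
\|f\|_{L^2}\le C\|f^s\|_{L^2}.
\end{equation}

Next, $g'=\psi^*g$ agrees with $g_0$ near $\partial M_1$ and has the same lens data. Let $\gamma_0:[0,\ell]\to M_1$ be a maximal unit speed geodesic of $g_0$. The $g'$-geodesic $\gamma$ with the same initial data has the same endpoint at time $\ell$. Since $\ell$ is uniformly bounded, Gronwall's inequality gives $\|\gamma-\gamma_0\|_{C^1}\le C\|f\|_{C^1}$.

The $g'$-energies of $\gamma_0$ and $\gamma$ are $\ell+If(\gamma_0)$ and $\ell$. The curve $\gamma$ is a critical point of this energy among curves with the given endpoints. Taylor's formula therefore gives
\begin{equation}\label{quad}
\sup|If|\le C\|f\|_{C^1}^2 .
\end{equation}
No minimizing property is used here, so conjugate points cause no difficulty.

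Take $N$ from Theorem~\ref{stab} for $M_1$, with $m=2$ and $j=0$, and put $a=n/2+2$. Choose $l>\max(N,a)$ with $2(1-N/l)(1-a/l)\ge3/2$. For $k$ large and $\epsilon$ small, $\|f\|_{H^l}\le1$. Sobolev embedding and interpolation then give $\|f\|_{C^1}\le C\|f\|_{L^2}^{1-a/l}$. Combining (\ref{gauge}), (\ref{holder}) and (\ref{quad}), we obtain
\[
\|f\|_{L^2}\le C\|If\|_{L^2}^{1-N/l}\le C\|f\|_{L^2}^{3/2}.
\]
For small $\epsilon$ this forces $f=0$.

So $\psi$ is an isometry from $g_0$ to $g$, and in particular it is smooth. It is the identity near $\partial M_1$. The normal geodesics from $\partial M_1$ to $\partial M$ are the same for the two metrics, so $\psi$ is the identity on $M_1\setminus M^\circ$. Its restriction to $M$, composed with the first change of variables, is the required diffeomorphism.
\end{proof}

\end{document}
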